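\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{On the subgroup growth of finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20E07, 20F05, 20E18, 20F67}

\begin{abstract}
We study the rates of subgroup growth that are possible for finitely presented groups. We prove that every sufficiently regular, efficiently computable growth type between $n^{\log n}$ and $2^{\sqrt n}$ occurs, and that the gap theorem for linear groups fails for finitely presented groups. The same types occur for compact, non-positively curved square complexes. The proof constructs finitely presented groups whose finite quotients are, up to central and cyclic extensions, prescribed products of alternating groups.
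\end{abstract}

\maketitle

\section{Introduction}

For a finitely generated group $G$, let $s_n(G)$ be the number of subgroups of index at most $n$. We say that $G$ has \emph{growth type} $f$ if $\log s_n(G)\asymp\log f(n)$, meaning that the ratio of the two sides lies between positive constants for all large $n$. (This is \emph{strict} growth type in \cite{LS}. Logarithms are to base $2$.)

For linear groups there is a gap theorem: if the growth is not polynomial, then $s_n(G)\geq n^{c\log n/\log\log n}$ for some $c>0$ and infinitely many $n$ \cite{Lub,LS}. Finitely generated groups in general are much more flexible. Lubotzky, Pyber and Shalev \cite{LPS} found an example inside this gap, and Segal \cite{Seg} found arbitrarily slow non-polynomial growth. Pyber \cite{Pyb04} realized all sufficiently regular types between $n^{\log n}$ and $n^n$. Further constructions appear in \cite{KN,BSP}.

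These constructions do not provide finite presentations, and Lubotzky and Segal leave the following among the open problems of \cite{LS}.

\begin{question}\label{q:spectrum}
Which growth types occur for finitely presented groups?
\end{question}

Arithmetic groups supply the types $n^{\log n/\log\log n}$ and $n^{\log n}$ \cite{Lub,LS}, and Segal and Shalev \cite{SS} gave metabelian examples of type $2^{n^{1/d}}$ for integers $d\geq2$. This leaves two conspicuous gaps. To our knowledge, no finitely presented group has been shown to have its growth type in either of them.

\begin{question}\label{q:upper}
Is there a finitely presented group whose growth type is faster than $n^{\log n}$, but slower than $2^{n^\varepsilon}$ for every $\varepsilon>0$?
\end{question}

\begin{question}\label{q:lower}
Is there a finitely presented group whose growth type is faster than polynomial, but slower than $n^{\log n/\log\log n}$?
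\end{question}

We shall answer both questions in the affirmative. Since $s_n(G)$ can be computed from a finite presentation, a realization theorem needs some hypothesis of computability. Call $h:\N\to(0,\infty)$ \emph{admissible} if $h(n)/\log n$ is eventually non-decreasing, $h(n)/\sqrt n$ is eventually non-increasing, and some integer-valued function $h'\asymp h$ is computable in time polynomial in $\log n$.

\begin{theorem}\label{t:fast}
If $h$ is admissible and $h(n)\geq(\log n)^2$ for all large $n$, then there is a finitely presented group of growth type $2^{h(n)}$.
\end{theorem}

For example, one obtains the type $n^{(\log n)^a}$ for every rational $a\geq1$, and $2^{n^\alpha}$ for every real algebraic number $\alpha\in(0,\frac12]$.

\begin{theorem}\label{t:slow}
For every rational $\beta\in[0,2]$ there is a finitely presented group of growth type $n^{\log n/(\log\log n)^\beta}$.
\end{theorem}

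Our starting point is a device of Bridson and Wilton \cite{BW1,BW2}: one can impose a relation on finite covers alone by attaching an object that has no finite covers. They replace the discs of a presentation complex for a group $G$ by cylinders leading to a complex of Wise \cite{Wise}. The result is a compact, non-positively curved square complex $X$ with an epimorphism $\pi_1X\to G$ through which every homomorphism to a finite group factors; see \cite[Section 7]{BW1} and \cite[Proposition 3.5]{BW2}. In particular $s_n(\pi_1X)=s_n(G)$ for all $n$.

\begin{corollary}
Each growth type in Theorems \ref{t:fast} and \ref{t:slow} is attained by the fundamental group of a compact, non-positively curved square complex.
\end{corollary}

The same principle drives the proof of our main technical result, Theorem \ref{t:main}. Our groups act on coloured discrete tori with marked axes, and we have to exclude unintended finite quotients. For this we need a relation saying that the translates of an axis cover the torus. We cannot write it down, since the number of translates is unbounded. Instead we attach, away from the axis, a structure with no finite realization: a translation that is conjugate to its square and yet exchanges two colours. The missing relation then holds in every finite quotient (Lemma \ref{l:cover}).

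Several other ingredients have precedents. The use of elements conjugate to their squares goes back to Higman \cite{Hig}. Our generators are modelled on those of alternating full groups \cite{Nek}, and we recognize alternating groups by Carmichael's presentation, as in \cite{GKKL}. Adjusting subgroup growth by means of products of alternating groups is the method of \cite{LPS,Pyb04}.

We do not answer Question \ref{q:spectrum} in full: we obtain no new types below $n^{\log n/(\log\log n)^2}$ or above $2^{\sqrt n}$. Nor do we claim that our groups are residually finite. The upper limit arises because a torus with $N^2$ points carries only $O(N)$ independent colours in our construction.

\begin{question}
Does Theorem \ref{t:fast} extend to the range between $2^{\sqrt n}$ and $n^n$?
\end{question}

\section{Rules and their models}

Fix a finite set of \emph{symbols}, two of which are called $Z$ and $E$. An \emph{atom} is an expression $P(\ell+c)$, where $P$ is a symbol, $c\in\Z$, and $\ell$ is one of the linear forms $x$, $y$, $x+y$. We call $\ell$ the \emph{direction} of the atom.

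\begin{definition}
A \emph{rule} $\psi$ is a finite conjunction of Boolean combinations of atoms, which includes the conjuncts
\begin{equation}\label{e:copy}
Z(y)\to\big(P(x)\leftrightarrow P(x+y)\big),\qquad Z(x)\to\big(P(y)\leftrightarrow P(x+y)\big)
\end{equation}
for every symbol $P$, and the conjuncts
\begin{equation}\label{e:parity}
Z(\ell)\to\big(E(\ell)\wedge E(\ell-1)\big),\qquad \neg Z(\ell)\to\big(E(\ell)\leftrightarrow\neg E(\ell-1)\big)
\end{equation}
for $\ell=x$ and $\ell=y$. For odd $N$, a \emph{model} of \emph{size} $N$ assigns a subset of $\Z/N$ to each symbol, with $Z=\{0\}$, in such a way that $\psi$ holds for all $x,y\in\Z/N$. We write $m_\psi(N)$ for the number of models of size $N$.
\end{definition}

The compulsory conjuncts cost nothing: \eqref{e:copy} is automatic in a model, and \eqref{e:parity} says that $E=\{0,2,\dots,N-1\}$. A \emph{translate} of $\psi$ is obtained by substituting $x+a$ and $y+b$ for $x$ and $y$, where $a,b\in\Z$.

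For $k\geq8$, let $2.\Alt(k)$ denote the double cover of $\Alt(k)$, which is its universal central extension. We write $|\mathfrak m|$ for the size of a model $\mathfrak m$.

\begin{theorem}\label{t:main}
For every rule $\psi$ there is a finitely presented group $G_\psi$ with the following properties.
\begin{enumerate}
\item For each finite set $\mathcal M$ of models, some quotient of $G_\psi$ contains $\prod_{\mathfrak m\in\mathcal M}\Alt(10|\mathfrak m|^2)$ with index at most $2$.
\item Each finite quotient $F$ of $G_\psi$ has a normal subgroup $D$ such that $F/D$ is cyclic and $D$ is a quotient of $\prod_{\mathfrak m\in\mathcal M}2.\Alt(10|\mathfrak m|^2)$ for some finite set $\mathcal M$ of models.
\end{enumerate}
\end{theorem}

To apply this theorem we need rules with a prescribed number of models. These come from the usual encoding of computations in finite structures; compare \cite{JS,Lyn}.

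\begin{proposition}\label{p:models}
If $h$ is admissible, then there is a rule $\psi$ such that $\log m_\psi(N)\asymp h(N^2)$ as $N\to\infty$ through the odd integers.
\end{proposition}

\begin{proof}
Identify $\Z/N$ with $\{0,\dots,N-1\}$. We first describe two things that a rule can express.

\emph{Parameters.} For a symbol $A$, the conjuncts
\begin{gather*}
Z(x)\to\big(A(x)\wedge A(x+1)\wedge\neg A(x-1)\big),\\
\big(A(x)\wedge\neg Z(x)\big)\to A(x-1)
\end{gather*}
say that $A=\{0,\dots,a-1\}$ for some $a$ with $2\leq a<N$. The condition $y=a$ is then expressed by $A(y-1)\wedge\neg A(y)$.

\emph{Arrays.} A word $w$ of length $N$ over a fixed alphabet can be stored in finitely many symbols. A conjunct with hypothesis $y=a$ can relate the letters near position $n=x+y$ to those near $x=n-a$. So we may require $w(n)$ to be a given function of the values at $n$ of previously introduced symbols, and of the letters
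\[
w(n-1),\quad w(n-a-1),\quad w(n-a),\quad w(n-a+1).
\]
Here we use none of these letters if $n=0$, only the first if $0<n<a$, and all but the second if $n=a$. These cases are recognized using $Z(x+y)$, $A(x+y)$ and $Z(x)$. Since $a\geq2$, exactly one word satisfies such a recursion. If it is written in rows of length $a$, each letter depends on its predecessor and on the three letters above it. The first column can be flagged, by copying a flag down from position $0$.

One such array is a binary counter. Its rows display $0,1,2,\dots$, with the least significant digit first and the carry passed along each row. A further flag records that an earlier row consisted entirely of ones. This flag is raised exactly at the positions $n\geq\nu(a)$, where $\nu(a)=a2^a$. Another such array lists the successive configurations of a deterministic one-tape Turing machine, which rejects if its head would leave the row, together with a flag recording that the machine has accepted.

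Let $j(a)$ be the largest $b\in[2,a]$ with $\nu(b)\leq h'(\nu(a)^2)$, or $2$ if there is none. Since $\nu(b+1)\leq3\nu(b)$ and $h(n)=O(\sqrt n)$, we have
\[
\nu(j(a))\asymp h(\nu(a)^2).
\]
Fix a machine that decides whether $b=j(a)$ in polynomial time, when $a$ and $b$ are given in unary on two tracks.

Our rule has three parameters $a,b,c$, with $a,b\leq c$, and three arrays. Two are counters, of widths $a$ and $b$. The third has width $c$ and runs the machine on the input $(a,b)$, which its first row reads from the symbols defining $a$ and $b$. At position $N-1$, recognized by $Z(x+1)$, we require the first counter and the machine to have raised their flags. Thus $\nu(a)<N$ and $b=j(a)$. Finally, there is one more symbol, which is required only to be false wherever the second counter has raised its flag.

Each feasible triple $(a,b,c)$ contributes exactly $2^{\nu(j(a))}$ models. Hence $\log m_\psi(N)\leq3\log N+O(h(N^2))=O(h(N^2))$. For the lower bound, take the largest $a$ with $\nu(a)<N$. The computation on $(a,j(a))$ needs time and space polynomial in $\log N$, so a feasible $c$ exists when $N$ is large. Moreover $\nu(a)\asymp N$, so $h(\nu(a)^2)\asymp h(N^2)$ by admissibility.
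\end{proof}

\section{Splittings}

In this section we explain how to treat certain homomorphisms as Boolean variables. The difficulty is that, in an arbitrary group, two such variables need not have a conjunction.

Let $S=2.\Alt(10)$, with central involution $\zeta$, so that $H_1(S)=H_2(S)=0$. Each $3$-cycle has a unique lift of order $3$, which we also call a $3$-cycle. For $I\subseteq\{1,\dots,10\}$, let $S_I$ be generated by the $3$-cycles supported in $I$. If $I$ and $J$ are disjoint, then $S_I$ and $S_J$ commute. If $|I|\geq5$, then $S_I$ is perfect and contains $\zeta$.

\begin{definition}
Let $\iota:S\to F$ be a homomorphism. A \emph{splitting} of $\iota$ is a homomorphism $p:S\to F$ for which there is a homomorphism $\bar p:S\to F$ such that $p(S)$ commutes with $\bar p(S)$ and $\iota(s)=p(s)\bar p(s)$ for all $s$.

Given a finite set $\Omega$, a homomorphism $\phi:S^\Omega\to F$ and $U\subseteq\Omega$, let $\phi_U:S\to F$ be the restriction of $\phi$ to the diagonal of $S^U$. A finite family of splittings is \emph{compatible} if there is a single $\phi$, with $\phi_\Omega=\iota$, such that each member has the form $\phi_U$.

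Two splittings $p,q$ are \emph{separated} if $p(S_I)$ commutes with $q(S_J)$ whenever $I\cap J=\emptyset$.
\end{definition}

Compatible splittings are separated, and if $p,q$ are separated then so are $\bar p,q$. For compatible splittings we define $\phi_U\wedge\phi_V=\phi_{U\cap V}$. This does not depend on $\phi$, because $(p\wedge q)([s,s'])=[p(s),q(s')]$ and $S$ is perfect. The same formula shows that
\begin{equation}\label{e:meet}
(p\wedge q)(S_I)\subseteq\<p(S_I),q(S_I)\>\quad\text{if }|I|\geq5.
\end{equation}
Note that $p\wedge q$ is also a splitting of $q$, with complement $\bar p\wedge q$.

Let $\Lambda=(S\times S)*_S(S\times S)$, amalgamated along the diagonals. Two splittings define a homomorphism $\alpha_{p,q}:\Lambda\to F$, given by $(p,\bar p)$ on the first factor and by $(q,\bar q)$ on the second. The two coordinates of $\{0,1\}^2$ define in this way an epimorphism $\Lambda\to S^4$; call its kernel $K$. Then $p$ and $q$ are compatible if and only if $\alpha_{p,q}(K)=1$. The exact sequence $H_2(S^4)\to K/[\Lambda,K]\to H_1(\Lambda)$ has trivial outer terms, so
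\begin{equation}\label{e:K}
K=[\Lambda,K].
\end{equation}

\begin{lemma}\label{l:factor}
Suppose that $p$ and $q$ are separated, and that $d$ is compatible with each of them. Then $\alpha'=\alpha_{p\wedge d,\,q\wedge d}$ and $\alpha''=\alpha_{p\wedge\bar d,\,q\wedge\bar d}$, formed from splittings of $d$ and $\bar d$ respectively, have commuting images. Their product is $\alpha_{p,q}$.
\end{lemma}

\begin{proof}
Let $p_1,p_2\in\{p,\bar p,q,\bar q\}$ and let $\sigma,\tau$ be $3$-cycles. We must show that $(p_1\wedge d)(\sigma)$ commutes with $(p_2\wedge\bar d)(\tau)$. Conjugation by $d(s)$ fixes the second element and replaces $\sigma$ by $s\sigma s^{-1}$ in the first. So we may assume that $\sigma\in S_I$ and $\tau\in S_J$ for disjoint sets $I,J$ of size $5$. By \eqref{e:meet}, the two elements lie in $\<p_1(S_I),d(S_I)\>$ and $\<p_2(S_J),\bar d(S_J)\>$. These groups commute, as the splittings involved are pairwise separated. The product of $\alpha'$ and $\alpha''$ is therefore a homomorphism, and it agrees with $\alpha_{p,q}$ on both factors of $\Lambda$.
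\end{proof}

\begin{lemma}\label{l:pairwise}
Pairwise compatible splittings $p_1,\dots,p_m$ are compatible.
\end{lemma}

\begin{proof}
We use induction on $m$, for all $F$ and $\iota$ at once. Put $d=p_m$ and apply Lemma \ref{l:factor} to $p_i,p_j$, where $i,j<m$. For $\kappa\in K$ we have $\alpha'(\kappa)=\alpha''(\kappa)^{-1}$, which commutes with $\alpha'(\Lambda)$. So $\alpha'(K)=1$ by \eqref{e:K}.

Thus the $p_i\wedge d$ with $i<m$ are pairwise compatible splittings of $d$, in the group $F'$ generated by their images and $d(S)$. By induction they arise from a single homomorphism $S^{\Omega'}\to F'$. Likewise the $p_i\wedge\bar d$ arise from some $S^{\Omega''}\to F''$. The groups $F'$ and $F''$ commute by Lemma \ref{l:factor}, and the product $S^{\Omega'\sqcup\Omega''}\to F$ gives rise to all the $p_i$.
\end{proof}

The last lemma of this section allows compatibility to be checked on a covering family.

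\begin{lemma}\label{l:transfer}
Let $p$ and $q$ be separated. Let $\mathcal D$ be a set of splittings, each compatible with $p$ and with $q$, whose images generate a group containing $\iota(S)$. Suppose that for each $d\in\mathcal D$ there is a splitting $q'$, compatible with $p$ and with $d$, such that $q\wedge d=q'\wedge d$. Then $p$ and $q$ are compatible.
\end{lemma}

\begin{proof}
Put $\alpha=\alpha_{p,q}$ and apply Lemma \ref{l:factor} with $d\in\mathcal D$. The triple $p,q',d$ is compatible by Lemma \ref{l:pairwise}, so $\alpha'=\alpha_{p\wedge d,\,q'\wedge d}$ kills $K$. Hence $\alpha(K)=\alpha''(K)$ commutes with $d(S)$. Letting $d$ vary, we see that $\alpha(K)$ commutes with $\iota(S)$.

The elements of $\Lambda$ whose images centralize $\alpha(K)$ form a normal subgroup. It contains the amalgamated copy of $S$, which normally generates $\Lambda$. So $\alpha([\Lambda,K])=1$, and \eqref{e:K} completes the proof.
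\end{proof}

\section{Proof of Theorem \ref{t:main}}

Let
\[
Q=\<u,v,t\mid [u,v]=1,\ tut^{-1}=u^2,\ tvt^{-1}=v^2\>,
\]
and identify $\<u,v\>$ with $\Z^2$. We write $Q_i$ for the $i$-th factor of $Q^{10}$ and $q_i$ for the copy of $q\in Q$ in $Q_i$. For $g\in\Z^2$, put $g_I=\prod_{i\in I}g_i$ and $g_*=g_1\cdots g_{10}$.

Let $T$ be the finite set of truth assignments to the atoms of $\psi$ that satisfy $\psi$, and let $\iota:S\to S^T$ be the diagonal. An atom $\xi$ of $\psi$ is true on a subset of $T$, and so defines a splitting $[\xi]$ of $\iota$. By \eqref{e:copy}, all atoms of the form $P(\ell)$ occur in $\psi$.

\begin{definition}
The group $G=G_\psi$ is the quotient of $Q^{10}*S^T$ by the following relations.
\begin{enumerate}
\item[(R1)] $\iota(s)q_i\iota(s)^{-1}=q_{s(i)}$ for $s\in S$ and $q\in Q$.
\item[(R2)] $Q_i$ commutes with $[P(\ell)](\sigma)$ for each $3$-cycle $\sigma$ fixing $i$.
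\item[(R3)] $g_*\,[P(\ell)](s)\,g_*^{-1}=[P(\ell-\ell(g))](s)$ for $s\in S$ and $g\in\Z^2$, whenever the atom on the right occurs in $\psi$.
\item[(R4)] Each $t_i$ centralizes the image of $\rho=[Z(x)]\wedge[Z(y)]$.
\end{enumerate}
\end{definition}

This group is finitely presented. Indeed, (R1) and (R2) need only be imposed on generators, and in (R3) it suffices to take a generator of $\ker\ell$ and one further $g$ for each atom.

Let $G_0$ be the normal closure of $S^T$ in $G$. In $G/G_0$, relation (R1) identifies the commuting groups $Q_i$ with each other. So $G/G_0$ is a quotient of the abelianization of $Q$, and is cyclic.

\begin{proof}[Proof of Theorem \ref{t:main}(1)]
A model of size $N$ gives an action of $G$ on $(\Z/N)^2\times\{1,\dots,10\}$. The group $Q_i$ acts on the $i$-th \emph{layer} $(\Z/N)^2\times\{i\}$, with $\Z^2$ acting by translations and $t$ by doubling. Each point of $(\Z/N)^2$ determines an element of $T$, and the corresponding coordinate of $S^T$ permutes the ten points above it. Relations (R1)--(R3) are immediate, and (R4) holds because doubling fixes the origin.

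The group $G_0$ acts by even permutations. Conjugating $\rho(S)$ by translations of the separate layers, we obtain every $3$-cycle that meets three different layers. So the image of $G_0$ is $\Alt(10N^2)$.

The action determines the model: if $o$ is a point moved by $\rho(S)$, then $c\in P$ if and only if $u_*^co$ is moved by $[P(x)](S)$. Suppose that two models gave the same kernel on $G_0$. The resulting isomorphism of alternating groups would be induced by a bijection of the underlying sets. This bijection would be $G$-equivariant, because the alternating group has trivial centralizer in the symmetric group, and so the models would be equal.

Thus distinct models give distinct non-abelian simple quotients of $G_0$, and $G_0$ maps onto their product. The image of $G$ modulo this product is cyclic and has exponent at most $2$.
\end{proof}

We turn to assertion (2). By (R1), each $g_*$ centralizes $\iota(S)$. We may therefore use the formula in (R3) to define a splitting $[\xi]$ in $G$ for \emph{every} atom $\xi$. The atoms of any translate of $\psi$ then give compatible splittings, and any conjunction of them and their complements that contradicts this translate is trivial.

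\begin{lemma}\label{l:local}
Relation {\rm(R2)} holds for all atoms, any two atoms give separated splittings, and any two atoms of different directions give compatible splittings.
\end{lemma}

\begin{proof}
Let $\sigma$ be a $3$-cycle with support $I$, and choose $g$ with $\ell(g)=-c$. By (R2),
\[
[P(\ell+c)](\sigma)=g_I\,[P(\ell)](\sigma)\,g_I^{-1},
\]
which proves the first assertion. Suppose that $\tau$ has support $J$ disjoint from $I$, and that $\ell'(g')=-c'$. Then $g_Ig'_J$ conjugates the commuting elements $[P(\ell)](\sigma)$ and $[P'(\ell')](\tau)$ to $[P(\ell+c)](\sigma)$ and $[P'(\ell'+c')](\tau)$. This proves the second assertion. If $\ell\neq\ell'$, then $(\ell,\ell'):\Z^2\to\Z^2$ is onto, so we can take $g=g'$. Conjugation by $g_*$ gives the third assertion.
\end{proof}

For the rest of this section we work in a finite quotient $F$ of $G$, keeping the same notation. Each $u_i$ and $v_i$ is conjugate to its square, so has odd order. Let $M$ be an odd common multiple of these orders. Then $[P(\ell+c)]$ depends only on $c$ modulo $M$. The next lemma is the relation promised in the introduction.

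\begin{lemma}\label{l:cover}
For $\ell=x$ and for $\ell=y$, the images of the splittings $[Z(\ell+c)]$, $c\in\Z$, generate a subgroup of $F$ containing $\iota(S)$.
\end{lemma}

\begin{proof}
Call this subgroup $H$, and write $d_c=[Z(\ell+c)]$ and $e_c=[E(\ell+c)]$. By \eqref{e:parity},
\[
e_c(s)=d_c(s)\,\bar e_{c-1}(s),\qquad e_{c-1}(s)=d_c(s)\,\bar e_c(s).
\]
Hence $He_c(s)=H\bar e_{c-1}(s)$ and $H\bar e_c(s)=He_{c-1}(s)$. Since $M$ is odd, $M$ steps give $He_0(s)=H\bar e_0(s)$. So $e_0(s)\bar e_0(s^{-1})\in H$ for all $s$.

The subgroup of $S\times S$ generated by the pairs $(s,s^{-1})$ contains $(1,[s,s'])$ for all $s,s'$, and is therefore the whole group. Thus $H$ contains $e_0(S)$ and $\bar e_0(S)$, and hence $\iota(S)$.
\end{proof}

\begin{lemma}\label{l:classical}
In $F$, the family of all splittings $[\xi]$ is compatible.
\end{lemma}

\begin{proof}
By Lemmas \ref{l:pairwise} and \ref{l:local}, we need only consider splittings $p,q$ given by atoms of the same direction. We apply Lemma \ref{l:transfer}, with $\mathcal D$ supplied by Lemma \ref{l:cover}, according to the following table.
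\[
\begin{array}{c|c|c}
q&d&q'\\ \hline
{[P(x+b)]}&[Z(y+c)]&[P(x+y+b+c)]\\
{[P(y+b)]}&[Z(x+c)]&[P(x+y+b+c)]\\
{[P(x+y+b)]}&[Z(y+c)]&[P(x+b-c)]
\end{array}
\]
In each row the three directions are distinct, which gives the required compatibilities. A translate of \eqref{e:copy} gives $q\wedge d=q'\wedge d$.
\end{proof}

Let $\omega$ be a truth assignment to all the atoms $P(\ell+c)$ that has period $M$ in $c$. Let $\phi_\omega:S\to F$ be the conjunction of the splittings of the true atoms and the complements of those of the false atoms. Let $\Omega$ be the set of $\omega$ for which $\phi_\omega$ is non-trivial. The groups $\phi_\omega(S)$ commute with each other, and their product contains the image of $S^T$. Each $\omega\in\Omega$ satisfies all translates of $\psi$. The group $\Z^2$ acts on $\Omega$, with
\[
(g\omega)\big(P(\ell+c)\big)=\omega\big(P(\ell+c+\ell(g))\big),\qquad g_*\phi_\omega g_*^{-1}=\phi_{g\omega}.
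\]
Finally, (R1), Lemma \ref{l:local} and \eqref{e:meet} show that
\begin{equation}\label{e:layer}
Q_i\text{ centralizes }\phi_\omega(S_I)\text{ whenever }i\notin I.
\end{equation}

\begin{lemma}\label{l:orbits}
Each $\Z^2$-orbit in $\Omega$ contains a point $\omega_0$ that records the truth values at $(0,0)$ in some model. If the model has size $N$, then the stabilizer of $\omega_0$ is $N\Z^2$. The group $\phi_{\omega_0}(S)$ is centralized by every $t_i$, and by every $g_i$ with $g\in N\Z^2$.
\end{lemma}

\begin{proof}
An alternating sequence cannot have odd period. So, by \eqref{e:parity}, each $\omega$ makes some $Z(x+a)$ and some $Z(y+b)$ true. Translating, we find $\omega_0$ for which $Z(x)$ and $Z(y)$ are true.

By \eqref{e:copy}, $\omega_0$ gives the same value to $P(x+c)$, $P(x+y+c)$ and $P(y+c)$. Let $P\subseteq\Z$ be the set of $c$ for which this value is true. By \eqref{e:copy} again, each element of $Z$ is a common period of these sets. Conversely each common period lies in $Z$, since $0\in Z$. Hence $Z=N\Z$ for some $N$ dividing $M$. The sets $P$ descend to $\Z/N$, where they form a model because $\omega_0$ satisfies all translates of $\psi$. The description of the stabilizer follows.

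By \eqref{e:layer} and (R4), $t_i$ centralizes $\rho(S)$ and some $\phi_{\omega_0}(\sigma)$ with $\sigma$ a $3$-cycle. The $\rho(S)$-conjugates of this element generate $\phi_{\omega_0}(S)$, so $t_i$ centralizes $\phi_{\omega_0}(S)$. If $g\in N\Z^2$, then $g_*$ centralizes this group too, and hence so does $t_ig_*t_i^{-1}g_*^{-1}=g_i$.
\end{proof}

In particular, distinct orbits give distinct models. Let $O=\Z^2\omega_0$ be an orbit. Given $f:\{1,\dots,10\}\to O$, write $f(i)=g^{(i)}\omega_0$, and let $\phi_f$ be the conjugate of $\phi_{\omega_0}$ by $\prod_ig^{(i)}_i$. This is well defined by Lemma \ref{l:orbits}, and it equals $\phi_\omega$ when $f$ has constant value $\omega$. The $\phi_f$ are permuted under conjugation by the translations $g_i$ and, by Lemma \ref{l:orbits}, under conjugation by the $t_i$.

Let $D$ be generated by the groups $\phi_f(S)$, for all orbits $O$ and all $f$. Then $D$ is perfect, and it is the image of $G_0$ in $F$, so $F/D$ is cyclic. By \eqref{e:layer}, the elements $\phi_\omega(\zeta)$ generate a central subgroup $W$ of $F$. It remains to identify $D/W$.

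Call a subset of $O\times\{1,\dots,10\}$ \emph{transverse} if its points lie in distinct layers. By \eqref{e:layer}, for a $3$-cycle $\sigma$ the element $\phi_f(\sigma)$ depends only on the restriction of $f$ to the support of $\sigma$. So each $3$-cycle $(a\,b\,c)$ with transverse support determines an element $\<abc\>\in D/W$. Since $\phi_f$ induces a homomorphism $\Alt(10)\to D/W$, we have the following property.
\begin{enumerate}
\item[($*$)] The elements $\<abc\>$ supported in a given transverse set satisfy all relations that hold between the corresponding $3$-cycles.
\end{enumerate}

\begin{lemma}\label{l:disjoint}
Elements $\<abc\>$ and $\<a'b'c'\>$ with disjoint supports commute, whether or not they belong to the same orbit.
\end{lemma}

\begin{proof}
Suppose first that at most one layer meets both supports. Conjugating by translations of the other layers, we bring the elements to the form $\phi_\omega(\sigma)$ and $\phi_{\omega'}(\tau)$. If no layer is shared, then $\sigma$ and $\tau$ are disjoint. If one is shared, then $\omega\neq\omega'$. In both cases the elements commute.

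In general, choose points $e,e'$ over the orbit of the first element, in two layers that meet neither support. By ($*$), $\<abc\>$ is a word in $\<aee'\>$, $\<bee'\>$ and $\<cee'\>$, and the first case applies to each of these.
\end{proof}

\begin{lemma}\label{l:alt}
For each orbit $O$ there is a homomorphism from $\Alt(O\times\{1,\dots,10\})$ to $D/W$ that sends each transverse $3$-cycle $(a\,b\,c)$ to $\<abc\>$.
\end{lemma}

\begin{proof}
Such a homomorphism exists on $\Alt(\Delta_0)$, where $\Delta_0=\{\omega_0\}\times\{1,\dots,10\}$. Suppose that we have one, $\theta$, on $\Alt(\Delta)$ for some $\Delta\supseteq\Delta_0$. We extend it over one more point $c$. Choose distinct $a,b\in\Delta_0$ outside the layer of $c$. Carmichael's presentation \cite{Car} of $\Alt(\Delta\cup\{c\})$ has generators $x_e=(a\,b\,e)$ for $e\neq a,b$, and relations $x_e^3=(x_ex_{e'})^2=1$ for $e\neq e'$.

We send $x_c$ to $\<abc\>$, and must check that $(\<abc\>\theta(x_e))^2=1$ for $e\in\Delta\smallsetminus\{a,b\}$. By ($*$), this holds for some $e\in\Delta_0$. The group $\Alt(\Delta\smallsetminus\{a,b\})$ is generated by transverse $3$-cycles, so its image centralizes $\<abc\>$ by Lemma \ref{l:disjoint}. It permutes the points $e$ transitively, so the relation holds for every $e$, and $\theta$ extends.

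Call a pair $(a',b')$ in $\Delta$, with $\{a',b',c\}$ transverse, \emph{good} if $\theta(a'\,b'\,c)=\<a'b'c\>$. If $(a',b')$ is good and $b''\in\Delta$ lies in a fourth layer, then $(a',b'')$ is good: conjugate by $(b'\,b''\,e)$, with $e\in\Delta_0$ in a fifth layer, and use ($*$). The first entry may be changed in the same way. Four such moves, passing through two otherwise unused layers, lead from $(a,b)$ to any pair. So every pair is good.
\end{proof}

By Lemmas \ref{l:orbits}, \ref{l:disjoint} and \ref{l:alt}, $D/W$ is a quotient of a product of groups $\Alt(10|\mathfrak m|^2)$ indexed by distinct models. It is therefore itself such a product. As $D$ is a perfect central extension of $D/W$, it is a quotient of the product of the double covers. This proves Theorem \ref{t:main}.

\section{Proofs of Theorems \ref{t:fast} and \ref{t:slow}}

We need to count subgroups in products of double covers. The following estimate is in the spirit of those for alternating groups in \cite{LPS,Pyb04}. We use two published facts: $\Sym(r)$ has at most $2^{O(r^2)}$ subgroups \cite{Pyb93}, and each of them is generated by at most $r$ elements \cite{Jer}.

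\begin{lemma}\label{l:count}
There is an absolute constant $C$ with the following property. Let $\Delta$ be a finite disjoint union of sets $\Delta_j$ of sizes $k_j\geq10$, and put $k(\delta)=k_j$ for $\delta\in\Delta_j$. Let $\mathcal R_n$ be the collection of subsets $R\subseteq\Delta$ such that $k(\delta)\leq n$ for all $\delta\in R$ and $\prod_{\delta\in R}k(\delta)\leq n^C$. Then
\[
s_n\Big(\prod_j2.\Alt(\Delta_j)\Big)\leq n^C\sum_{R\in\mathcal R_n}2^{C|R|^2}.
\]
\end{lemma}

\begin{proof}
Let $\widetilde H$ be a subgroup of index at most $n$, with image $H$ in $A=\prod_j\Alt(\Delta_j)$. Let $B\lhd H$ be generated by the $3$-cycles in $H$. Call the orbits of $B$ \emph{blocks}. Then $B$ is the product of the alternating groups on the blocks. Let $b_j$ be the number of blocks in $\Delta_j$.

The fourth power of any lift of a $3$-cycle is its lift of order $3$. So $\widetilde H$ contains the group $\widetilde B$ generated by these lifts of the $3$-cycles in $B$. In particular it contains every factor with $b_j=1$, and we ignore these factors from now on. For the others $k_j\leq n$, since $H\cap\Alt(\Delta_j)$ is a proper subgroup of index at most $n$.

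We claim that $[A:B]\leq n^{O(1)}$. As $H$ permutes the blocks, $|H/B|\leq\prod_j2^{b_j}b_j!$, and it suffices to bound this product. If $2\leq b_j\leq4$, then $H$ does not project onto $\Alt(\Delta_j)$. So there are at most $\log n$ such $j$, and they contribute $n^{O(1)}$.

For the remaining $j$ we use Bochert's argument \cite[Section 3.3]{DM}. Let $Y$ consist of one point from each block, so that no $3$-cycle of $H$ is supported in $Y$. Let $U\subseteq Y$ be maximal among the sets that support no non-trivial element of $H$. Then $Y\smallsetminus U$ supports no such element either. For if such an element moved a point $\delta$, maximality would give another, supported in $U\cup\{\delta\}$ and moving $\delta$, and their commutator would be a $3$-cycle. Therefore both $\prod_j\Alt(U\cap\Delta_j)$ and $\prod_j\Alt((Y\smallsetminus U)\cap\Delta_j)$ meet $H$ trivially, and
\[
\prod_j|\Alt(\lceil b_j/2\rceil)|\leq n^2.
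\]
For $b\geq5$ we have $2^bb!\leq|\Alt(\lceil b/2\rceil)|^{O(1)}$, so the claim follows.

Number the points of each $\Delta_j$, and record the sizes of its blocks by their $b_j-1$ proper partial sums. This gives a set $R\subseteq\Delta$ of size $r=\sum_j(b_j-1)$. The $j$-th factor contributes at least
\[
\frac{k_j!}{2\,(k_j-b_j+1)!}\geq\frac12\,k_j^{(b_j-1)/2}\geq k_j^{(b_j-1)/6}
\]
to $[A:B]$. Hence $R\in\mathcal R_n$ if $C$ is large enough. The partitions with given block sizes form a single $A$-orbit, so there are at most $[A:B]\leq n^{O(1)}$ of them for each $R$ that arises.

Finally, fix the partition, and let $\widetilde L$ be its stabilizer in the product of double covers. Then $\widetilde H$ is determined by a subgroup of $\widetilde L/\widetilde B$. The action on oriented blocks, of which there are at most $4r$, exhibits $\widetilde L/\widetilde B$ as a central extension of a subgroup of $\Sym(4r)$ by an elementary abelian $2$-group of rank at most $r$. A subgroup is specified by its image, its intersection with this kernel, and lifts of at most $4r$ generators of the image. There are $2^{O(r^2)}$ possibilities.
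\end{proof}

Now let $h$ be admissible, let $\psi$ be the rule given by Proposition \ref{p:models}, and put $G=G_\psi$.

\begin{lemma}\label{l:growth}
There are constants $c_1,c_2>0$ such that, for all large $n$,
\[
c_1h(n)\leq\log s_n(G)\leq c_2\big(h(n)+(\log n)^2\big).
\]
If $h(n)=O((\log n)^a)$, then the term $(\log n)^2$ may be replaced by $(\log n)^2/(\log\log n)^{2/a}$.
\end{lemma}

\begin{proof}
Let $N$ be the largest odd integer with $20N^2\leq n$. Point stabilizers in Theorem \ref{t:main}(1) give $s_n(G)\geq m_\psi(N)$. Since $h(N^2)\asymp h(n)$, this is the lower bound.

For the upper bound, choose a finite quotient $F$ with $s_n(F)=s_n(G)$, and let $D$ be as in Theorem \ref{t:main}(2). A subgroup $H$ of index at most $n$ in $F$ is determined by $H\cap D$, by the cyclic group $HD/D$, and by the coset of $H\cap D$ that lies in $H$ above a chosen generator of $HD/D$. Hence $s_n(F)\leq n^2s_n(D)$.

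We apply Lemma \ref{l:count} to the product of which $D$ is a quotient. By Proposition \ref{p:models}, there are at most $2^{O(h(k))}$ points $\delta$ with $k(\delta)=k$, uniformly in $F$. As $h(k)/\log k$ is eventually non-decreasing, this number is at most $k^\lambda$ for all $k\leq n$, where $\lambda=O(h(n)/\log n)$. Consequently
\begin{align*}
|\mathcal R_n|&\leq n^{C(\lambda+2)}\prod_{k(\delta)\leq n}\big(1+k(\delta)^{-\lambda-2}\big)\\
&\leq n^{C(\lambda+2)}\exp\Big(\sum_{k\geq10}k^{-2}\Big)=2^{O(h(n))}.
\end{align*}
Each $R\in\mathcal R_n$ has size $r=O(\log n)$, which gives the first upper bound.

If $h(k)=O((\log k)^a)$, then at most $2^{O((\log k)^a)}$ points have $k(\delta)\leq k$. So at least half the points of $R$ satisfy $\log k(\delta)\geq c(\log r)^{1/a}$, for a fixed $c>0$. Thus $r(\log r)^{1/a}=O(\log n)$, and $r=O(\log n/(\log\log n)^{1/a})$.
\end{proof}

Theorem \ref{t:fast} follows at once. For Theorem \ref{t:slow} with $0\leq\beta\leq1$, take $h(n)=(\log n)^2/(\log\log n)^\beta$ for large $n$, and apply Lemma \ref{l:growth} with $a=2$.

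For $1<\beta\leq2$, take $h(n)=(\log n)^a$ with $a=2/\beta<2$. Lemma \ref{l:growth} gives the required upper bound. For the lower bound, let $N$ be the least odd integer with $m_\psi(N)\geq\log n$, and put
\[
k=10N^2,\qquad j=\Big\lfloor\frac{\log(n/2)}{3\log k}\Big\rfloor .
\]
Then $\log k=O((\log\log n)^{\beta/2})$ and $j\leq m_\psi(N)$. By Theorem \ref{t:main}(1), a quotient of $G$ contains $\Alt(k)^j$ with index at most $2$. The subgroups lying between $\Alt(k-3)^j$ and $(\Alt(3)\times\Alt(k-3))^j$ have index at most $2k^{3j}\leq n$ in this quotient. They correspond to the subspaces of $\mathbb F_3^j$, of which there are at least $3^{\lfloor j^2/4\rfloor}$. Hence $\log s_n(G)$ is at least a positive multiple of $(\log n)^2/(\log\log n)^\beta$ for all large $n$, and Theorem \ref{t:slow} is proved.

\end{document}
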